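\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\prop}[1]{\par\medskip\noindent{\bf Proposition #1:} }
\newcommand{\prf}{\par\smallskip\noindent{\bf proof:} }
\newcommand{\done}{\hfill$\Diamond$\par\medskip}

\begin{document}

\title[Simple integrable systems]{Simple algebraically integrable systems and Dynkin diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, in any number of degrees of freedom, the weighted homogeneous algebraic completely integrable systems with surjective moment map whose hamiltonians have weights strictly between once and twice the weight of the symplectic form. Up to isogeny they are products of systems of type $A_k$, $D_k$, $E_6$, $E_7$, $E_8$ and $F_4$. No Lax pair, spectral curve or polarisation type is assumed.
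\end{abstract}

\section{Weighted Homogeneous Integrable Systems}

Let $(M,\omega)$ be a smooth irreducible algebraic symplectic variety of dimension $2n$, for example $\C^{2n}$. Independent Poisson commuting functions on $M$ define a moment map
\[ f=(H_1,\ldots,H_n):M\longrightarrow B=\C^n .\]
The system is {\em algebraic completely integrable} \cite{ACI} if the general fibre $f^{-1}(b)$ is a Zariski open part of an abelian variety $\cA_b$ on which the hamiltonian vector fields $\chi_j$ are translation invariant. It is {\em weighted homogeneous} if $\C^*$ acts on $M$ so that $\omega$ has weight $w>0$ and $H_j$ has weight $h_j$. We order the weights as $h_1\le\ldots\le h_n$.

Such systems have mostly been studied one at a time. For cubic potentials in the plane one has $w=5$. Two of the {\sc H\'enon--Heiles} potentials give systems of this kind, with weights $(6,6)$ and $(6,8)$. {\sc Semmel} and {\sc van Straten} \cite{SvS} proved that the potential of {\sc Dorizzi, Grammaticos} and {\sc Ramani} (DGR), with weights $(6,12)$, gives another one, whose tori are $(1,6)$-polarised. They stress how rare integrable systems are, and one would like to have a list.

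The same list is sought in $N=2$ superconformal field theory, where $B$ is the Coulomb branch and the $h_j/w$ are its scaling dimensions \cite{DW}. For $n=1$ the answer comes from {\sc Kodaira}'s singular fibres. For $n=2$ there is extensive work of {\sc Argyres} and {\sc Martone} \cite{AM} on families of genus two curves, and of {\sc Cecotti} \cite{Cec}. For larger $n$ there are restrictions on the weights \cite{CC}, \cite{Chi} and criteria for the tori to be constant \cite{CDMM}. We know of no classification by weights that holds for all $n$.

We call a weighted homogeneous algebraic completely integrable system {\em simple} if $f$ is surjective and
\[ w<h_j<2w\qquad (j=1,\ldots,n).\]
On $\C^{2n}$ with positive weights the first inequality is automatic (Remark 1). The second marks the point where moduli appear: for every elliptic curve $E$ the resolution of $(E\times\C)/\pm1$ is a system with $h_1=2w$.

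Let $\cE$ generate the $\C^*$-action and put $\lambda=\iota_{\cE}\omega/w$, so that $d\lambda=\omega$. The {\em actions} of the system are the multivalued functions
\[ a_\delta=\oint_\delta\lambda,\qquad \delta\in H_1(\cA_b,\Q).\]
We compare them with periods of the following families of plane curves $F(x,y)=0$. The parameter $t_d$ has weight $d$, and $w$ is the weight of $dx\wedge dy$.
{\small
\[
\begin{array}{l|l|c|c}
 & F & w & n\\ \hline
A_k\ (k\ge2) & y^2+x^{k+1}+\sum_{0\le i<(k-1)/2}t_{k+1-i}\,x^i & (k+3)/2 & \lfloor k/2\rfloor\\
D_k\ (k\ge4) & xy^2+x^{k-1}+\sum_{0\le i<(k-2)/2}t_{2k-2-2i}\,x^i & k & \lfloor (k-1)/2\rfloor\\
E_6 & y^3+x^4+t_8y+t_9x+t_{12} & 7 & 3\\
E_7 & y^3+x^3y+t_{12}y+t_{14}x+t_{18} & 10 & 3\\
E_8 & y^3+x^5+t_{18}x^2+t_{20}y+t_{24}x+t_{30} & 16 & 4\\
F_4 & y^3+x^4+t_8y+t_{12} & 7 & 2
\end{array}
\]}

\bigskip
\centerline{\bf Theorem}
\medskip
{\em For a simple system, a homogeneous linear change of the hamiltonians identifies $B$ with a product of parameter spaces from the table. The actions form the direct sum of the rational spans of the periods $\oint y\,dx$ of these families, each span multiplied by a non-zero constant. In particular $\cA_b$ is isogenous to the product of the Jacobians of the corresponding curves, where for $F_4$ one takes the Prym variety of $x\mapsto-x$. Conversely, every row of the table comes from a simple system.}
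\bigskip

The curves of types $A$, $D$, $E$ are those of the Argyres--Douglas theories \cite{AD}, \cite{EHIY}. The new statement is that the table is complete. The classification is up to isogeny, so it does not determine the polarisation type. The DGR system has $h_2=12>2w$ and is not simple.

\section{The strategy}

We restrict the periods to lines parallel to the axis of the heaviest hamiltonian and differentiate them ``one half times'' along these lines. This Euler transform, the middle convolution of {\sc Katz} \cite{Katz}, produces a Hodge structure of weight two. The inequality $h_n<2w$ forces it to have type $(1,1)$, so its monodromy is finite. The local monodromies then determine a Weyl group $W$, and the transformed periods give a polynomial map from $B$ to the orbit space of $W$. We show that the monodromy at infinity is a Coxeter element. This identifies the map, and Abel's inversion formula recovers the actions.

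That small weights lead to a definite form and to Dynkin diagrams is familiar from simple singularities \cite{AGV} and from the work of {\sc Cecotti} and {\sc Vafa} \cite{CV} on two-dimensional field theories. For $n=1$ the lattices that occur are akin to the Mordell--Weil lattices of {\sc Shioda} \cite{Shi}. Proposition 2 is a variant of the description of singular fibres by {\sc Hwang} and {\sc Oguiso} \cite{HO}. The results that we quote are stated in parts {\bf A}, {\bf B}, {\bf C} of the appendix.

\section{The actions}

Fix a simple system and let $u_1,\ldots,u_n$ be the coordinates on $B$. Outside a $\C^*$-invariant hypersurface the $\cA_b$ form a smooth projective family. The form $\omega$ is invariant under the flows, so $\omega$ and $\lambda$ extend to this family. Let $V$ be the variation of Hodge structure $H^1(\cA_b,\Q)$. We choose a polarisation and write $|\cdot|$ for Hodge norms. Then $\lambda$ is a section of $F^1$ of weight $w$. Since $d\lambda=\omega$, the map
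\[ v\longmapsto\eta_v:=\nabla_v\lambda\]
is an isomorphism from the tangent bundle of the base to $F^1$. We write $\eta_j$ for the image of $\partial/\partial u_j$. The dual isomorphism identifies $du_j$ with $\pm\chi_j\in\Lie\cA_b$, and this gives a norm on covectors. Put $\rho=\sum_j|u_j|^{1/h_j}$. Vectors and covectors with constant coefficients are called {\em constant}.

\prop{1} One has $|du_j|\le C\rho^{\,h_j-w}$. For every constant covector $\xi\ne0$ the function $\log|\xi|$ extends to a plurisubharmonic function on $B$.

\prf Let $Z\subset B$ be an irreducible hypersurface. As $f$ is surjective, some component of $f^{-1}(Z)$ dominates $Z$. Choose a discrete valuation ring $S$ over $\mathcal O_{B,Z}$, in a finite extension of $\C(B)$, such that the generic torus has a rational point and semistable reduction, and the normalisation of $M\times_B\operatorname{Spec}S$ is smooth over $S$ at some point of the special fibre.

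The field $\chi_j$ is tangent to the fibres and lifts to this normalisation. The smooth locus maps to the N\'eron model $N$ by the N\'eron mapping property \cite{BLR}. Hence $\chi_j$ is a regular section of the pull-back of $\Lie N$, and so lies in $\Lie N$. By (A2) its norm is bounded near a general point of $Z$.

By (A1) the function $\log|\xi|$ is plurisubharmonic. It is locally bounded above outside codimension two, so it extends to $B$ and is locally bounded above everywhere. The inequality follows by homogeneity.\done

Until the converse part of the theorem we use only $V$, $\lambda$, Proposition 1 and the inequalities $w<h_j<2w$.

\prop{2} Let $Z=\{\phi=0\}$ be an irreducible hypersurface and let $T$ be the monodromy of $V$ around it.\\
(i) $T$ is trivial, or a transvection, or has order $3$, $4$ or $6$ with $\rk(T-1)=2$.\\
(ii) Near a general point of $Z$ one has $|\eta_j|=O(|\phi|^{-1/3})$, and $a_\delta\to0$ for $\delta\in\im(T-1)$.\\
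(iii) $|\lambda|\le C\rho^w$ on $B$.

\prf Let $u_k$ be a variable of largest weight in $\phi$. A general line parallel to the $u_k$-axis meets $Z$ transversally, say at $p$. On this line $\log|\xi|$ is subharmonic and grows at most like $\frac{h_n-w}{h_k}\log|u_k|$. As $h_n-w<w<h_k$, every constant covector $\xi\neq0$ vanishes at $p$ to an order in $[0,1)$. So the basis in (A2) can be chosen constant, and all $\eta_j$ have order $>-1$ along $Z$.

Expand $\lambda$ in powers of $\phi$ and $\log\phi$ with flat coefficients. Since its normal derivative has order $>-1$, we get
\[ \lambda=\lambda_0+O(|\phi|^{\epsilon}),\qquad\epsilon>0,\]
where $\lambda_0$ is $T$-invariant and depends only on the coordinates along $Z$. The same holds for the tangential derivatives. Invariant flat sections have bounded norm. Thus $\lambda$ and the $\eta_v$ with $v$ tangential are bounded, and $a_\delta\to0$ on $\im(T-1)$.

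It follows that a constant covector whose norm tends to zero at $p$ is conormal to $Z$ at $p$. So at most one member of the basis has this property. It is a multiple of $d\phi(p)$ and involves only $du_j$ with $h_j\le h_k$. The growth argument now bounds its order by $\nu\le 1-w/h_k<\frac12$. The eigenvalues of $T$ are $1$ and $e^{\pm2\pi i\nu}$, and $T$ preserves a lattice. Hence $\nu\in\{0,\frac16,\frac14,\frac13\}$, and (A2) gives (i) and (ii).

Finally $|\lambda|^2$ is a K\"ahler potential for the metric $|\eta_v|^2$. It is thus plurisubharmonic, and it is locally bounded outside codimension two. This gives (iii) as before.\done

Let $\Sigma$ be the union of the hypersurfaces with $T\ne1$. The variation extends to $B\setminus\Sigma$, and the proof shows that $v\mapsto\eta_v$ remains an isomorphism there.

\prop{3} A splitting $V=V_1\oplus V_2$ of rational variations of Hodge structure comes from a homogeneous linear splitting $B=B_1\times B_2$. The variation $V_i$ and the component $\lambda_i$ of $\lambda$ are pulled back from $B_i$.

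\prf The projector onto $V_1$ has bounded norm and acts on the tangent bundle. By Propositions 1 and 2(ii) its matrix entries are holomorphic, hence polynomials of weights $h_i-h_j<w$. So they are constant, and they define the splitting of $B$. We have $\nabla_v\lambda_1=0$ for $v$ tangent to $B_2$. The derivatives of $\lambda_1$ span $F^1V_1$, so $V_1$ is constant along $B_2$, and likewise for $V_2$.\done

The factors again satisfy Proposition 1. {\em From now on $V$ is irreducible.} We put $h=h_n$. As $h<2w$, we may rescale all weights so that
\[ w=\frac h2+1 .\]
The weights are now rational numbers, and $h>2$.

\section{The Euler transform}

Let $B_{\rm top}\subset B$ be the span of the axes of weight $h$. We choose the coordinates so that the last axis is general in $B_{\rm top}$, and write $g=u_n$. A {\em line} now means a line parallel to the $g$-axis. A hypersurface is {\em vertical} if it is a union of lines. Let $L$ be a very general line. It meets $\Sigma$ in points $g_1,\ldots,g_N$ with monodromies $T_i$. Let $T_\infty$ be the monodromy along a large circle.

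\prop{4} $V|_L$ has no invariants. There are numbers
\[0<\gamma_1\le\ldots\le\gamma_n\le\tfrac12-\tfrac1h\]
and a basis $v_j$ of constant vectors such that, up to logarithmic factors, $|\sum c_j\eta_{v_j}|\asymp\sum|c_j||g|^{-\gamma_j}$ at infinity on $L$. The eigenvalues of $T_\infty$ are $e^{\pm2\pi i\gamma_j}$, and $h_j\ge w+h\gamma_j$.

\prf The invariants on the general lines form a subvariation of $V$ by (A1). If this were all of $V$, then $\lambda|_L$ would be an entire function of growth $O(|g|^{w/h})$. It would be constant, which contradicts $\eta_n\ne0$.

By Proposition 1 a constant covector $\xi\ne0$ grows at most like $|g|^{1/2-1/h}$ on $L$. It is unbounded: otherwise the subharmonic function $\log|\xi|$ is constant, and $\xi$ is flat by (A1). So (A2) gives a constant basis of covectors with growth exponents $\gamma_j$ in the stated range. We let $v_j$ be the dual basis. The span of $du_1,\ldots,du_j$ has growth exponent at most $(h_j-w)/h$, which gives the last inequality.\done

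For $b=(u_1,\ldots,u_{n-1},g)$, let $s$ denote the last coordinate on the line through $b$. Let $C_b$ be the complete double cover $z^2=s-g$ of this line. We define $U_b$ as the odd part of $H^1(C_b,j_*V)$. These spaces form a local system $U$ outside $\Sigma$ and finitely many vertical hypersurfaces, and $U$ contains an invariant lattice $\Lambda$. The restriction $U|_L$ is described in (A3). Its rank is $\mu=\sum\rk(T_i-1)$. Its local monodromies $R_i$ are reflections, or rotations of a plane of order $3$, $4$ or $6$, and
\begin{equation}\label{sum}
U=\bigoplus_i\im(R_i-1).
\end{equation}

\prop{5} $U_b$ is of Hodge type $(1,1)$. It carries an invariant definite form, and the monodromy group $G$ of $U$ is finite.

\prf By (A4), a class of type $(2,0)$ is a square integrable form $\eta_{p(s)}\,dz$, where $p(s)$ is a holomorphic vector field along the punctured line. Proposition 1 bounds $|\eta_p|$ below by a multiple of $\|p\|(1+|s|)^{1/h-1/2}$, with $\|\cdot\|$ the Euclidean norm. So $p$ is entire, and $\|p\|^2|s|^{2/h-2}$ is integrable at infinity. Hence $p=0$. The polarisation of $U$ is therefore definite, and $G$ preserves a lattice.\done

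The transform of $\lambda$ is the following section of $U$:
\[ X:=\bigl[(s-g)^{-1/2}\eta_n\,ds\bigr].\]
It has weight $w-h/2=1$. For constant $v$, integration by parts gives
\[ Y_v:=\nabla_vX=\tfrac12\bigl[(s-g)^{-3/2}\eta_v\,ds\bigr].\]
We regard $X$ as a multivalued map into a fixed vector space $U_\C$. By (A3) a vanishing cycle $\delta\in\im(T_i-1)$ defines a linear form on $U$, and
\begin{equation}\label{abel}
\langle X,\delta\rangle=\int_{g_i}^g(s-g)^{-1/2}\,\partial_sa_\delta\,ds .
\end{equation}

\prop{6} (i) If $I$ is a $G$-invariant polynomial of degree $d$, then $I(X)$ is a polynomial on $B$ of weight $d$. In particular $|X|\le C\rho$.\\
(ii) No non-zero rational linear form vanishes identically on $X|_L$.

\prf (i) It suffices to bound $X$ near general points of hypersurfaces. For non-vertical components of $\Sigma$ this follows from \eqref{abel} and Proposition 2(ii).

Let $b$ approach a general point of a vertical hypersurface. A disc $|s-g|<2r$ of fixed radius in the line through $b$ stays disjoint from $\Sigma$. By the Schwarz lemma the norm of a flat section varies by a bounded factor on $|s-g|<r$. Let $v$ be the constant vector equal to the Euler field at $b$. Then $X(b)=Y_v(b)$, and on the line
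\[\eta_v=w\lambda-h(s-g)\eta_n .\]
This is uniformly bounded on $|s-g|<r$, by Proposition 2(iii) and Cauchy's inequality.

Near $z=0$ the form $z^{-2}\eta_v\,dz$ has an odd primitive $P$. Let $\psi$ be a radial cut-off function supported in $|z|^2<r$. Then $Y_v$ has the square integrable representative
\[ z^{-2}\eta_v\,dz-d(\psi P)=(1-\psi)z^{-2}\eta_v\,dz-P\,d\psi .\]
The first term on the right has type $(2,0)$. By Proposition 5 it is orthogonal to all odd harmonic forms. The second term has uniformly bounded $L^2$-norm. By (A4) the class $X(b)$ is bounded.

(ii) As $L$ is very general, such a form vanishes on $X$ on an open subset of $B$. These forms make up a $G$-invariant subspace. By \eqref{sum} and definiteness it is not fixed by all the $R_i$, so it contains a vanishing cycle $\delta\ne0$. The Abel transform \eqref{abel} is injective and $a_\delta(g_i)=0$. Thus $a_\delta=0$ on an open subset of $B$. Then $\delta$ annihilates $F^1$ and, being real, is zero. This is a contradiction.\done

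Let $c=R_1\cdots R_N$ be the monodromy of $U$ along a large circle in $L$. Let $U_-$ be its $(-1)$-eigenspace and $U_+$ the sum of the other eigenspaces. Put
\[ \zeta=e^{2\pi i/h},\qquad\theta_j=\tfrac12-\gamma_j\in[\tfrac1h,\tfrac12),\qquad e_j=h+1-h\theta_j .\]
The last statement of Proposition 4 now reads
\begin{equation}\label{bound}
e_j\le h_j .
\end{equation}
A loop in the space of general lines, lifted with $g$ large and constant, defines a {\em vertical monodromy}. These commute with $c$, and together with the $R_i$ they generate $G$.

\prop{7} (i) For large $g$ there is an isomorphism $U_+\cong V\otimes g^{-1/2}$, compatible with vertical monodromy. The eigenvalues of $c$ on $U_+$ are $e^{\pm2\pi i\theta_j}$.\\
(ii) As $g\to\infty$ on $L$,
\[ Y_{v_j}=X_jg^{\theta_j-1}+o(g^{\theta_j-1}),\qquad X=X_0g^{1/h}+o(g^{-1/2}).\]
Here $X_1,\ldots,X_n$ are independent eigenvectors of $c$ with eigenvalues $e^{2\pi i\theta_j}$. The vector $X_0$ is non-zero, satisfies $cX_0=\zeta X_0$, and is fixed by all vertical monodromies.\\
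In particular $X$ is generically an immersion.

\prf For large $g$ the dual of $U$ is the direct sum of two spaces of twisted cycles. The first consists of the cycles in a fixed disc containing all $g_i$. On these $c$ acts as $-1$, and $Y_v$ is $O(g^{-3/2})$. The second consists of the circles $|s|=|g|$, beginning and ending at $g$, with arbitrary coefficient in $H_1(\cA_b,\Q)$. On these $c$ acts as $-T_\infty$. This gives (i). It also shows that $T_\infty$ has finite order, so no logarithms occur in Proposition 4.

Integration over the circle sends a term $s^\nu$ in the expansion of $\eta_v$ to a non-zero multiple of
\[ \frac{g^{\nu-1/2}}{\Gamma(-\nu)\,\Gamma(\nu+\frac12)} .\]
This does not vanish for $\nu=-\gamma_j$, and the formula for $Y_{v_j}$ follows.

Euler's identity gives $X-hg\,\partial_gX=\sum_{j<n}h_ju_j\,\partial_jX=o(g^{-1/2})$. Comparing Puiseux coefficients yields the formula for $X$. If $X_0$ were zero, then $\partial_gX$ would be $o(g^{-3/2})$, contrary to the first formula. Finally, $\partial_jX_0=\lim g^{-1/h}\partial_jX=0$, so $X_0$ is flat as the line varies.\done

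\section{The Weyl group}

Let $R\in G$ be a conjugate of one of the $R_i$. Define $W_R$ as the group of orthogonal maps $\sigma$ with $(\sigma-1)\Lambda\subset(R-1)\Lambda$. Let $W$ be the group generated by all $W_R$.

\prop{8} $W$ is a Weyl group of rank $\mu$, normalised by $G$. The element $c$ is a product of $\mu$ reflections that generate $W$. The component of $X_0$ in each irreducible factor of $W$ is non-zero.

\prf If $R$ is a reflection, then $W_R=\{1,R\}$. If $R$ is a rotation of order $3$, $4$ or $6$, then $\Lambda_R=(R-1)\Lambda$ is a hexagonal or square lattice. The projection of $\Lambda$ to its plane is $(R-1)^{-1}\Lambda_R$. So $W_R$ consists of the symmetries of $\Lambda_R$ that act trivially on $(R-1)^{-1}\Lambda_R/\Lambda_R$, a group of order $3$, $2$ or $1$ respectively. Thus $W_R$ is the Weyl group of type $A_2$, $B_2$ or $G_2$, and $R$ is a Coxeter element of it.

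The group $W$ preserves $\Lambda$, so it is finite. Every $R$ is conjugate to some $R_i$ by an element of $\langle R_1,\ldots,R_N\rangle$. Hence the $W_{R_i}$ generate $W$, and the first two statements follow from \eqref{sum}.

The $W$-invariants of $X$ are polynomials on $L$. If a component of $X_0$ were zero, the invariants of that component of $X$ would tend to zero, hence vanish. This contradicts Proposition 6(ii).\done

So on each factor $c$ is one of the {\em quasi-Coxeter elements} listed in part {\bf B}, and $\zeta$ is its eigenvalue of smallest positive argument. We put $\widehat G=WG$. This is a finite group, and $X$ induces a morphism $B\to U_\C/\widehat G$.

\prop{9} $W$ is irreducible, $\zeta$ is a simple eigenvalue of $c$, and $h_j<h$ for $j<n$.

\prf Let $U_\zeta$ be the eigenspace. By \eqref{bound} its dimension is at most $\dim B_{\rm top}$, and it meets every factor of $W$. So it is enough to show that $\dim B_{\rm top}=1$. Suppose not.

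Take a general $v\in B_{\rm top}$. Let $\Pi$ be the plane through $L$ in the direction $v$, with coordinates $(g,g')$ such that $L=\{g'=0\}$ and $v=\partial_{g'}$. Since the $g$-axis is general in $B_{\rm top}$, the curve $\Sigma\cap\Pi$ lies in a region $|g|\le C(1+|g'|)$. Outside this region the $U_+$-component $X_+$ is given by the circle integrals of Proposition 7, and so is holomorphic.

By homogeneity the limit
\[ X^\infty(g,g')=\lim_{t\to+\infty}t^{-1/h}X(tg,tg')\]
exists away from finitely many directions. It is one of the finitely many lifts of the restriction of $B\to U_\C/\widehat G$ to the corresponding plane in $B_{\rm top}$. The component $X_+$ converges uniformly near $(1,0)$. Therefore
\[ \ell(v):=\lim_{g\to+\infty}g^{1-1/h}Y_v=\partial_{g'}X_+^\infty(1,0)\]
exists. By Proposition 7(ii) the linear map $\ell:B_{\rm top}\to U_\zeta$ is injective, hence bijective.

As $L$ varies, $\ell(v)$ takes finitely many values, so it is flat. Thus the vertical monodromies fix $U_\zeta$ pointwise, and $G$ preserves each factor of $W$. If there were several factors, $U|_L$ would be a direct sum of local systems with disjoint sets of singular points. By (A3) the same would hold for $V|_L$. The corresponding summands would be sums of isotypic components, preserved by the full monodromy group. By (A1) this contradicts the irreducibility of $V$. So $W$ is irreducible and $\zeta$ is a multiple eigenvalue.

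Let $\tau$ be the vertical monodromy along a large circle $|g'|=t$. It is trivial on $U_+$, because $V$ has no singularities for $|g'|\le t$ and $g$ large. By part {\bf B} we conclude that $\tau=1$.

The points of $\Sigma$ on the line $g'=t$ form clusters according to the limits $\kappa_1,\ldots,\kappa_m$ of $g/g'$. Write $c=c_1\cdots c_m$, with $c_i$ the monodromy around the $i$-th cluster. The loop $(g,g')\mapsto e^{i\vartheta}(g,g')$ commutes with the loops around the clusters, and its monodromy is $c\tau=c$. So $c_1$ commutes with $c'=c_2\cdots c_m$.

Both $c_1$ and $c'$ are products of reflections in independent roots. Hence $\im(c_1-1)$ and $\im(c'-1)$ are the spans of these roots and are complementary. It follows that $(c_1-1)(c'-1)=0$, so the two spans are orthogonal. As $W$ is irreducible, $m=1$.

Now $X^\infty(g,1)$ is locally bounded, is $O(g^{1/h})$ at infinity, and branches only at $\kappa_1$, with monodromy $c$. The only exponent in $[0,1/h]$ that $c$ allows is $1/h$. So $X^\infty$ is a constant vector times $(g-\kappa_1g')^{1/h}$. Then $\ell(v)$ is proportional to $\ell(\partial_g)$, which contradicts the injectivity of $\ell$.\done

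\section{The monodromy at infinity}

Let $I_d$ denote basic invariants of $W$, indexed by their degrees. Let $D$ be the product of all roots. Let $\Delta$ be the product of the equations of the non-vertical components of $\Sigma$, each raised to the power $\rk(T-1)$. Then $\Delta$ is weighted homogeneous and has degree $\mu$ in $g$.

At $g_i$ the vector $X$ is fixed by $R_i$, so all roots of $W_{R_i}$ vanish on it. On the $g$-axis $X=X_0g^{1/h}$. Hence, if $X_0$ is {\em regular}, that is $D(X_0)\ne0$, then $\Delta$ does not vanish on the $g$-axis. In that case $\Delta$ contains the monomial $g^\mu$, and no $g_i$ escapes to infinity as the line varies.

\prop{10} $c$ is a Coxeter element.

\prf By Proposition 9 and part {\bf B} we have to exclude one infinite family and nine exceptional classes.

\medskip\noindent{\em Type $D_k$.} Let $c$ have two negative cycles of lengths $p>q\ge2$. Then $h=2p$, and $X_0$ vanishes on the second block of coordinates. The product of all $k$ coordinates of $X$ is a polynomial on $L$. By Proposition 7 it is $O(g^{1/2})\,o(g^{-q/2})$, so it is zero. This contradicts Proposition 6(ii).

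\medskip\noindent{\em The five classes with regular $X_0$.} In each case we single out a number $e$:
\[
\begin{array}{c|ccccc}
 &E_6(a_1)&E_7(a_1)&E_8(a_1)&E_8(a_2)&E_8(a_5)\\ \hline
h&9&14&24&20&15\\
e&8&12&20&18&14\\
e/\gcd(e,h)&8&6&5&9&14\\
\mu-\deg\Phi_e&2&3&0&2&2
\end{array}
\]
Here $\Phi_e$ is the cyclotomic polynomial. The number $e$ equals some $e_j$, and it is the only degree of $W$ congruent to $e_j$ modulo $h$.

The forms $dI_d(X_0)$ are a basis of $U_\C^*$. By $c$-invariance, $dI_d(X_0)$ vanishes on $X_j$ unless $d\equiv e_j$ modulo $h$. So $dI_e(X_0)(X_j)\ne0$, and $I_e(X)$ is not identically zero. The normaliser of $W$ is $\pm W$ and $e$ is even, so $I_e(X)$ is a polynomial on $B$. Its weight is less than $2w$, so it is linear. Choose a point $b$ on an axis of weight $e$ with $I_e(X(b))\ne0$.

By homogeneity $X(b)$ is an eigenvector, with eigenvalue $e^{2\pi i/e}$, of an element $\sigma\in\widehat G$. Since $\sigma$ is rational, the roots that vanish on $X(b)$ span a space of dimension at most $\mu-\deg\Phi_e$.

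Let $m$ be the multiplicity of $b$ as a zero of $\Delta$ on the line through $b$. On nearby general lines, the points $g_i$ close to $b$ provide $m$ independent roots by \eqref{sum}, and these vanish on $X(b)$. Also $\Delta$ is homogeneous and contains $g^\mu$. Therefore
\[ 0\le m\le\mu-\deg\Phi_e,\qquad m\equiv\mu\mod e/\gcd(e,h).\]
The only solution is $E_7(a_1)$ with $m=1$.

In this case the vertical monodromies lie in $W$ and fix a regular vector, so they are trivial. The zero set of $\Delta$ is smooth at $b$, and the local monodromy group at $b$ is generated by one reflection. The element $\sigma$ is induced by the stabiliser of $b$ in $\C^*$, so it normalises this group. Hence $\sigma\in W(A_1\times D_6)$. But no degree of that group is divisible by $12$, so it has no eigenvalue of order $12$.

\medskip
In the four remaining cases $\widehat G=W$, and all $I_d(X)$ are polynomials on $B$. Since $X$ is generically an immersion, $n$ of them are algebraically independent. We use \eqref{bound} and Proposition 9. The degrees are $2,6,8,10,12,14,18$ for $E_7$ and $2,8,12,14,18,20,24,30$ for $E_8$.

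\medskip\noindent{\em The class $E_7(a_2)$.} Here $h_1\ge8$ and $11\le h_2<h_3=12$. No monomial containing $u_2$ has a degree of $E_7$ as its weight. So the invariants do not depend on $u_2$, which is impossible.

\medskip\noindent{\em The class $E_7(a_3)$.} Here $h_1\ge8$ and $28/3\le h_2<h_3=10$. Only $I_8$, $I_{10}$, $I_{18}$ can be non-zero on $X$, so all three are. Thus $h_1=8$, and again $u_2$ occurs in no invariant.

\medskip\noindent{\em The class $E_8(a_7)$.} Here $h_1\ge8$ and $11\le h_2\le h_3<h_4=12$. The variables $u_2,u_3$ can occur only in $I_{20}$ and $I_{30}$. If one of them occurs in $I_{20}$, then $8<h_1\le9$. In that case no monomial containing $u_2$ or $u_3$ has weight $30$. So at most one invariant involves $u_2,u_3$, and the Jacobian has rank less than $4$.

\medskip\noindent{\em The class $E_8(a_4)$.} Here $h_1\ge12$, $h_2\ge14$ and $h_4=18$. We take as basic invariants the coefficients $t_d$ of the semi-universal deformation of $y^3+x^5$ (part {\bf C}). At $X_0$ only $t_{18}$ is non-zero. The curve $y^3+x^5+t_{18}x^2=0$ has a single cusp, so the roots vanishing on $X_0$ form a system $A_2$.

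These six roots also vanish on the Galois conjugates of $X_0$. So they span the plane on which $c$ has characteristic polynomial $\Phi_6$. By Proposition 7 they are $O(g^{-5/6})$ on $X|_L$. The other $234$ roots are $O(g^{1/18})$. Hence the polynomial $D(X)$ has degree at most $13-5=8$ in $g$.

Evaluated on $X$, the invariants $t_2,t_8,t_{20}$ vanish, $t_{12}$ and $t_{24}$ depend only on $u_1$, the invariant $t_{14}$ is linear, and $t_{18}$ is a non-zero multiple of $g$. So there is a constant vector $v\ne0$ that annihilates all basic invariants except $t_{30}$. Necessarily $\partial_vt_{30}\ne0$. Applying $\partial_v$ twice shows that $\partial^2D/\partial t_{30}^2$, evaluated on $X$, has degree at most $8$ in $g$.

On the other hand, $D$ is the discriminant of the deformation. For $y^3+x^5+t_{18}x^2+t_{30}$ it is a non-zero multiple of
\[ t_{30}^2\bigl(t_{30}^3+\tfrac{108}{3125}\,t_{18}^5\bigr)^2 .\]
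So that second derivative contains $g^{10}$. This contradiction completes the proof.\done

\section{Identification of the tori}

Now $h$ is the Coxeter number of $W$ and $X_0$ is regular. The numbers $e_1,\ldots,e_n$ are exactly the degrees of $W$ that exceed $w$.

\prop{11} $I_d(X)=0$ for $d\le w$. The functions $I_d(X)$ with $d>w$ are linear coordinates on $B$.

\prf For constant $v$ the derivative $\partial_vI_d(X)$ is a polynomial on $L$. By Proposition 7 it is $O(g^{(d-1)/h})\,o(g^{-1/2})$. For $d\le w$ it therefore vanishes, and $I_d(X)=0$ by homogeneity.

Let $\tau$ be the vertical monodromy around a vertical hypersurface. As no $g_i$ escapes to infinity, $\tau$ acts on $U_+$ as the local monodromy $T$ of $V$ around that hypersurface. It normalises $W$ and fixes $X_0$. If $W$ has type $D_4$, then $U_+$ is spanned by $X_0$ and $\overline X_0$, so $T=1$. Otherwise $\tau^2$ lies in $W$ and fixes a regular vector. Then $T^2=1$, and $T=1$ by Proposition 2(i). So $\tau$ is trivial on $U_+$.

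For $d>w$ the form $dI_d(X_0)$ vanishes on $U_-$. Hence $I_d\circ\tau-I_d$ has zero differential at $X_0$, and so is a sum of products of invariants of lower degree. Each product has a factor of degree at most $h/2<w$, so it vanishes on $X$. Thus $I_d(X)$ is single-valued, hence a polynomial on $B$. It is linear because $d<2w$. These $n$ linear forms are independent because $X$ is generically an immersion.\done

\noindent{\bf proof of the Theorem:} By Proposition 3 we may keep the assumption that $V$ is irreducible. If $W$ is simply laced, put $\widetilde W=W$. If $W$ has type $B_k$, $G_2$ or $F_4$, let $\widetilde W$ have type $D_{k+1}$, $D_4$ or $E_6$, where $D_3=A_3$. We regard $U$ as the fixed space of a diagram automorphism in the reflection representation of $\widetilde W$. The Coxeter numbers agree, and the roots of $\widetilde W$ restrict to multiples of the roots of $W$.

By Proposition 11 and part {\bf C}, the map $X$ identifies $B$ with the part of the semi-universal deformation of type $\widetilde W$ on which all parameters of weight $\le w$ vanish. For $F_4$ one has in addition $t_9=0$. These are the families in the table. We scale $g$ so that it is the constant term $t_h$.

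Let $\delta\in\im(T_i-1)$. As a linear form on $U$ it is the restriction of a rational combination of roots of $\widetilde W$ that vanish on $X(g_i)$. By part {\bf C}, $\langle X,\delta\rangle$ is a universal constant times a period of $dx\wedge dy/z$ on the surface $z^2+F=0$. The $2$-cycle is the suspension, over the path from $g_i$ to $g$, of a rational vanishing cycle $\delta'$ of the curves. Integrating first over the curves, we obtain
\[ \langle X,\delta\rangle=\kappa\int_{g_i}^g(s-g)^{-1/2}\,\partial_s\Bigl(\oint_{\delta'}y\,dx\Bigr)ds ,\]
where $\kappa\ne0$ does not depend on $i$ or $\delta$. We compare this with \eqref{abel}. The Abel transform is injective and both periods vanish at $g_i$, so
\[ a_\delta=\kappa\oint_{\delta'}y\,dx .\]
As $L$ is very general, this holds on an open subset of $B$. The vanishing cycles span $H_1(\cA_b,\Q)$ by Proposition 4. So every action is $\kappa$ times a rational period of $y\,dx$.

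The actions form a $\Q$-vector space of dimension $2n$. The residues of $y\,dx$ at infinity are polynomials of weight $w$ in the $t_d$, so they vanish. The curves have genus $n$, except for $F_4$. There $y\,dx$ is odd under $x\mapsto-x$, and the odd homology has rank $4=2n$. Hence the two spaces of periods coincide.

The space of actions determines the rational Hodge structure of $\cA_b$, because $F^1$ consists of the functionals $a\mapsto\partial_va(b)$. The same is true for the curves, since the $\partial(y\,dx)/\partial t_d$ are a basis of the holomorphic differentials (the odd ones for $F_4$). This gives the isogeny.

For the converse we use separation of variables, as in \cite{Van}. In types $A$, $D$, $E$ write $F=F_0+\sum t_dm_d(x,y)$. Let $M$ be the variety of unordered $n$-tuples of distinct points $p_i\in\C^2$ with $\det(m_d(p_i))\ne0$, and let $\omega=\sum dx_i\wedge dy_i$. The equations $F(p_i)=0$ define Poisson commuting functions $t_d$ on $M$. The Abel--Jacobi map embeds the general fibre in the Jacobian and linearises the flows. Every curve of the family is reduced, and no non-zero combination of the $m_d$ vanishes on it. So the moment map is surjective.

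For $E_6$ the curves are integral plane quartics, and the relative Jacobian over all of $B$ is a smooth symplectic group scheme \cite{DM}. The map $x\mapsto-x$, followed by inversion, is a symplectic involution of it. The identity component of its fixed locus is a simple system of type $F_4$.\done

\noindent{\bf Remarks:}

\smallskip\noindent
1) Let $M=\C^{2n}$ with positive weights and suppose $h_j\le w$. Then $\chi_j$ acts locally finitely on polynomials, so its flow is complete on the affine fibre. The divisor at infinity in $\cA_b$ would be invariant under a one-parameter group, which is impossible as it is ample. So for polynomial systems with surjective moment map, simplicity is the single inequality $h_n<2w$.

\smallskip\noindent
2) Surjectivity was used only in Proposition 1, and only at general points of hypersurfaces. So the theorem applies to the smooth locus of an equidimensional Lagrangian fibration over $\C^n$ with normal total space. In the language of \cite{DW}, it classifies up to isogeny the Coulomb branch geometries on $\C^n$ with all scaling dimensions strictly between $1$ and $2$.

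\smallskip\noindent
3) The rows of the table have different ratios $h_j/w$. So a simple system with irreducible $V$ is determined up to isogeny by its weights. For $n\ge5$ only the four hyperelliptic families $A_{2n}$, $A_{2n+1}$, $D_{2n+1}$, $D_{2n+2}$ occur.

\smallskip\noindent
4) The two H\'enon--Heiles systems of Section 1 have the weights of $A_2\times A_2$ and $D_5$. The curves of type $F_4$ have the automorphism $x\mapsto ix$, which acts as a scalar on the odd differentials. So the tori of this type are isogenous to the square of the elliptic curve with an automorphism of order $4$. This is a counterpart, among simple systems, of the splitting found in \cite{SvS} for the DGR system.

\section{Appendix}

\noindent{\bf A.} Let $V$ be a polarised variation of Hodge structure of weight one with an invariant lattice. Write $\Lie$ for the dual of $F^1$.

\smallskip\noindent
(A1) \cite{Del}, \cite{Sch}. For a holomorphic section $\xi$ of $\Lie$ the function $\log|\xi|$ is plurisubharmonic. If $|\xi|$ is constant along a curve, then $\xi$ is flat along it. Over a quasi-projective base $V$ is semisimple, its isotypic components are subvariations, and its invariants form a constant subvariation.

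\smallskip\noindent
(A2) \cite{Sch}. Over a punctured disc with coordinate $s$ and monodromy $T$, the bundle $\Lie$ has a frame $\xi_j$ with
\[ \Bigl|\sum c_j\xi_j\Bigr|\asymp\sum|c_j|\,|s|^{\nu_j}\,\bigl|\log|s|\bigr|^{-\epsilon_j/2},\qquad\nu_j\in[0,1),\quad\epsilon_j\in\{0,1\}.\]
The eigenvalues of $T$ are $e^{\pm2\pi i\nu_j}$. The indices with $\epsilon_j=1$ correspond to the Jordan blocks of size two, and there are no larger blocks. For semistable reduction the $\xi_j$ are a basis of the Lie algebra of the N\'eron model. The estimates are locally uniform near a general point of a hypersurface.

Suppose that all non-zero $\C$-linear combinations of a given meromorphic frame have orders in one half-open interval of length one. Then the $\xi_j$ can be chosen among these combinations, up to integer powers of $s$. Indeed, take a basis adapted to the filtration by growth. Its leading terms are independent, because distinct orders are incongruent modulo integers.

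\smallskip\noindent
(A3) \cite{Katz}, \cite{DR}. Let $V$ be a semisimple local system without invariants on $\C\setminus\{g_1,\ldots,g_N\}$. Assume that $-1$ is not an eigenvalue of any local monodromy, including the one at infinity. The local system $U$ of Section 4 is its middle convolution with the character $-1$. The dual of $U$ is the direct sum of the spaces $\im(T_i-1)$, where $\delta\in\im(T_i-1)$ stands for a path from $g_i$ to $g$ with coefficient $\delta$. The $i$-th summand is the image of $R_i-1$, and $R_i$ acts on it as $-T_i$. The convolution preserves direct sums, and applying it twice returns $V$.

\smallskip\noindent
(A4) \cite{Zuc}. On a complete curve $C$, the space $H^1(C,j_*V)$ is a polarised Hodge structure of weight two. It is the $L^2$-cohomology, and the harmonic forms decompose by type. The part of type $(2,0)$ consists of the square integrable holomorphic $1$-forms with values in $F^1$.

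\bigskip\noindent{\bf B.} An element of a Weyl group $W$ of rank $\mu$ is {\em quasi-Coxeter} if it is a product of $\mu$ reflections that generate $W$. The conjugacy classes are known \cite{Car}, \cite[\S3]{DLM}. For irreducible $W$ they are the Coxeter class, the classes in $D_{p+q}$ with two negative cycles of lengths $p\ge q\ge2$, and fifteen exceptional classes.

In nine exceptional classes the eigenvalue $e^{2\pi i/h}$ of smallest positive argument is simple. We list their characteristic polynomials and the resulting numbers $e_j$.
\[
\begin{array}{l|l|l||l|l|l}
E_6(a_1)&\Phi_9&6,8,9 & E_7(a_2)&\Phi_2\Phi_6\Phi_{12}&8,11,12\\
E_7(a_1)&\Phi_2\Phi_{14}&10,12,14 & E_7(a_3)&\Phi_2\Phi_6\Phi_{10}&8,28/3,10\\
E_8(a_1)&\Phi_{24}&14,18,20,24 & E_8(a_4)&\Phi_6\Phi_{18}&12,14,16,18\\
E_8(a_2)&\Phi_{20}&12,14,18,20 & E_8(a_7)&\Phi_6^2\Phi_{12}&8,11,11,12\\
E_8(a_5)&\Phi_{15}&9,12,14,15 &&&
\end{array}
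\]
For the classes on the left and for Coxeter elements, the corresponding eigenvector is regular \cite{Spr}.

The eigenvalue is multiple for $D_{2p}$ with $p=q$, and for the six classes
\[
\begin{array}{lll}
F_4(a_1):\ \Phi_6^2,& E_6(a_2):\ \Phi_3\Phi_6^2,& E_7(a_4):\ \Phi_2\Phi_6^3,\\
E_8(a_3):\ \Phi_{12}^2,& E_8(a_6):\ \Phi_{10}^2,& E_8(a_8):\ \Phi_6^4 .
\end{array}
\]
In these cases an orthogonal map that normalises $W$ and is trivial on $U_+$ is the identity. This is clear if $-1$ is not an eigenvalue. For $E_7(a_4)$ the normaliser is $W$, and $U_+$ contains a regular vector \cite{Spr}. For $D_{2p}$ with $p$ odd the normaliser consists of the signed permutations, and $U_+$ contains a vector whose coordinates have distinct non-zero squares.

\bigskip\noindent{\bf C.} Let $F_0(x,y)$ be a simple singularity with Weyl group $\widetilde W$ and reflection representation $\mathfrak h$. We use the following results of {\sc Brieskorn}, {\sc Looijenga} and {\sc Slodowy}; see \cite{Loo}, \cite{Slo}, \cite{AGV}.

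The base of the semi-universal deformation $F$ is $\mathfrak h/\widetilde W$, and its homogeneous coefficients $t_d$ are basic invariants. The discriminant is the product of all roots. The second homology of a smooth surface $z^2+F=0$ is the root lattice. Over the image of $X\in\mathfrak h$, the period of $dx\wedge dy/z$ on a root $\alpha$ is a universal constant times $\alpha(X)$. If $X$ is not regular, the roots vanishing on $X$ are the vanishing cycles of the singular points of the fibre. They are suspensions of vanishing cycles of the curve $F=0$.

\end{document}
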